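# Deterministic undirected shortest paths with real weights in $(m+n)\,2^{O(\log^* n)}$ time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic comparison–addition algorithm for single-source shortest paths in undirected graphs with nonnegative real weights. It runs in $O(m+n\log^{(h)}n)$ time for every fixed $h$, and in $(m+n)2^{O(\log^*n)}$ time when $h=\log^* n$. The best previous bound was $O(m+n\log\log\log n)$ expected time, by a randomized algorithm.

## 1. Introduction

We study single-source shortest paths (SSSP) in an undirected graph with $n$ vertices, $m$ edges and nonnegative real weights. In the comparison–addition model, reals can only be copied, added and compared. All other work is done on $O(\log n)$-bit words. The main known bounds are as follows.

| Source | Time | Type |
|---|---|---|
| Dijkstra; Fredman, Tarjan [1, 2] | $O(m+n\log n)$ | deterministic |
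| Pettie, Ramachandran [4] | $O(m\alpha(m,n)+n\log\log r)$, for weight ratio $r$ | deterministic |
| Duan, Mao, Shu, Yin [5] | $O(m\sqrt{\log n\log\log n})$ | randomized; derandomized by Yan [6] |
| Duan et al. [8], improving [7] | $O(m\sqrt{\log n}+\sqrt{mn\log n\log\log n})$ | deterministic, also directed |
| Kadria, Roditty [9] | $O(m\sqrt{\log n}\,(\log\log n\log\log\log n)^{1/4})$ | randomized |
| Grishin, Zabokritskiy [10] | $O(n\sqrt{\log n}\,(\log\log n)^{1/4})$, for $m=O(n)$ | deterministic, also directed |
| Gholami, Hajiaghayi [11] | $O(m+n\log\log\log n)$ expected | randomized |

Let $\log^{(h)}$ be the $h$-fold logarithm, truncated below at 1.

**Theorem 1.** There is a deterministic comparison–addition algorithm that, given an integer $h\ge1$, solves undirected SSSP with nonnegative real weights in time
$$2^{O(h)}\,\bigl(m+n\log^{(h)}n\bigr).$$
In particular, the time is $O(m+n\log^{(h)}n)$ for each fixed $h$, and $(m+n)2^{O(\log^*n)}$ for $h=\log^*n$.

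Taking $h=4$ already improves on [11] and removes its randomness. The time is linear whenever $m\ge n\log^{(h)}n$ for some fixed $h$. We do not obtain linear time for $m=O(n)$, and the constants are large.

**Idea.** Think of distance as time. A vertex whose edges all weigh at least $\rho$ need only be processed within about $\rho$ of its distance. If the integer part of $\log\rho$ is known, a system of countdown alarms does this cheaply. Finding these integers for all vertices is too expensive, so many vertices start asleep. A sleeping vertex passes its tentative distance to an awake vertex along a precomputed route.

When a block of sleeping vertices is reached, there are two cases.

- The awake vertices around it are all reached almost simultaneously. Then a constant number of recursive computations finish the block.
- One of them is still counting down at roughly the block's scale. Then *the countdown reveals that scale at no cost*, and we wake enough vertices to make the sleeping pieces exponentially smaller.

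**Credit.** Processing a light component ahead of the clock is due to Thorup [3] and was adapted to real weights in [4]. Attaching vertices to a few heap vertices comes from [5]. Spanning-tree regions around pivots, a Lipschitz coordinate with overlapping shells, and separate inward and outward phases appear in [11]. Our potentials are those of A* search [12], and our alarms resemble timing wheels [13]. The new ingredients are learning scales from running countdowns, and a layered structure that lets this be iterated.

We use the following results as black boxes:

- Fibonacci heaps, and minimum spanning trees in $O(m\beta)$ time, where $\beta=\min\{i\ge1:\log^{(i)}n\le m/n\}$ [2].
- Constant-time lowest common ancestors after linear preprocessing [14].
- Sorted lists with logarithmic search and constant-time updates at a known position [15].

## 2. Online solvers

Restrict to the component of the source, contract zero-weight edges and delete loops. Weights are now positive. The notation $O^*$ hides factors polynomial in $h$.

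Every real we form equals $(x-y)/2^p$, where $x,y$ are sums of input weights and $p=O(h)$. We store $x,y,p$ and align exponents by doubling. Thus addition, subtraction, comparison and halving cost $O^*(1)$. Larger multiples are formed by additions, which we count.

A *solver* receives a connected graph $H$ with vertex set $V$, $N$ vertices and $M$ edges. It also receives $\delta>0$ and a power $\epsilon\le1$ of $1/16$, such that $\epsilon w(e)\le\delta$ for every minimum spanning tree edge $e$. It supports the operations $\mathrm{Offer}(v,x)$ and $\mathrm{Advance}(\tau)$.

A sequence of operations is *legal* if the values $\tau$ are nondecreasing and every offer made after $\mathrm{Advance}(\tau)$ has $x>\tau+\delta$. For a legal sequence put
$$d(v)=\min\{x+\operatorname{dist}_H(u,v): \mathrm{Offer}(u,x)\text{ occurs in the sequence}\}.$$
The solver must satisfy two conditions.

- **(S1)** It reports each vertex $v$ at most once, with the value $d(v)$.
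- **(S2)** When $\mathrm{Advance}(\tau)$ returns, every $v$ with $d(v)\le\tau-\delta$ has been reported.

A *pass* on a connected vertex set computes distances in the induced subgraph from given initial values. It builds a fresh solver with $\epsilon=1$ and $\delta$ the largest edge weight. It offers the finite initial values, then advances to the least offer plus $\delta$ plus the total edge weight.

Let $B=\max(16,\lceil\log^{(h)}n\rceil)$ and $\lg x=\lfloor\log_2x\rfloor$. The *rank* of $H$ is the least $J\ge0$ with $\lg^{(J)}N\le B$.

**Proposition 2.** For rank $J\le h$ and $\epsilon\ge16^{J-h}$, there is a deterministic solver that handles $q$ operations in total time $O^*(63^J(M+NB)+q)$.

Theorem 1 follows by one pass on the input. A shortest-path tree is obtained by searching along tight edges.

For $J=0$, use Dijkstra's algorithm with a Fibonacci heap, extracting keys up to $\tau$. From now on let $J\ge1$ and assume that solvers of smaller rank exist. Put
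$$c_0=1,\qquad c_j=\lg^{(J-j+1)}N\quad(1\le j\le J),\qquad K=128,\qquad C=K^3.$$
For $j\ge1$, a graph with fewer than $c_j$ vertices has rank less than $j$. Since $c_1\le B$ and $\log c_j\le c_{j-1}+1$ for $j\ge2$,
$$\sum_{j=1}^{J}\frac{N}{c_{j-1}}\,(h+\log c_j)=O^*(NB).\tag{1}$$

## 3. The static structure

### 3.1 Anchors and atoms

Break weight ties consistently, and let $T_0$ be the minimum spanning tree of $H$. Cutting bottom-up splits any forest on $N$ vertices into components of fewer than $c$ vertices, by deleting at most $N/c$ vertices. Let $A=A_J$ be such a set for $T_0$ and $c=c_J$. Its members are the *anchors*.

Let $F\subseteq T_0$ be the minimum spanning tree of $H$ with $A$ contracted. View $F$ as a forest rooted at the anchors. Choose sets $A_J\subseteq\dots\subseteq A_0=V$ such that $|A_j|\le2N/c_j$ and the components of $F-A_j$ have fewer than $c_j$ vertices.

Let $\rho(v)$ be the largest weight on the $F$-path from $v$ to its root, with $\rho=0$ on $A$. Delete the parent edge of each $v$ whose parent edge weighs $\rho(v)$. The remaining components of $F$ are the *atoms*. Anchors are singleton atoms, every atom has fewer than $c_J$ vertices, and $\rho$ is constant on each atom.

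Every $F$-edge leaving an atom $Z$ weighs at least $\rho(Z)$. By the cut property,
$$w(uv)\ge\max(\rho(u),\rho(v))\quad\text{for every edge of $H$ between different atoms.}\tag{2}$$

Contracting $F$ turns $T_0\setminus F$ into a tree on the anchors. Let $\gamma(a,a')$ be the largest weight on its path from $a$ to $a'$. By the cycle property, an edge of $T_0\setminus F$ is at least as heavy as every edge on the root paths of its ends. Hence
$$\gamma(a,a')\le\operatorname{dist}(a,a')\le N\gamma(a,a').\tag{3}$$

### 3.2 Parts, patches and blocks

For $v\in S\subseteq V\setminus A$, let $f_S(v)$ be the length of the $F$-path from $v$ to its first ancestor outside $S$.

We define nested *parts*. The only part of level $J+1$ is $V$. Given a part of level $j+1$, remove its atoms that meet $A_j$, and call the rest $S$. The parts of level $j$ inside it are the components of $S$ under the edges with
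$$w(uv)\le C\min(f_S(u),f_S(v)).$$
Parts are unions of atoms, and there are none of level 0. For $v$ in such a part $P$,
$$\rho(v)\le f_P(v)\le f_S(v)\le\min\bigl(2f_P(v),\,c_j\rho(v)\bigr).\tag{4}$$
For the factor 2, note that if the $F$-path leaves $P$ by an edge $xu$ with $u\in S$, then $f_S(u)<w(xu)/C$.

A part $P$ of level $j\le J$ is *small* if $|P|<c_j$ and $f_P\le\delta/C$ on $P$. Otherwise it is *large*.

Let $L_j$ be the union of the small parts of level at most $j$. Thus $\emptyset=L_0\subseteq\dots\subseteq L_J$. A *state of layer $j$* is a pair $(v,j)$ with $v\in L_j$. Its *patch* $P$ is the small part containing $v$ whose level is highest among those at most $j$. Define
$$\chi(v,j)=\operatorname{dist}(v,V\setminus P).$$
One pass per patch computes $\chi$. It is nondecreasing in $j$, and
$$\rho(v)\le\chi(v,j)\le f_P(v)\le\min(c_j\rho(v),\,\delta/C).\tag{5}$$

Within one layer we identify states with their vertices. The *sheets* of a patch are its components under the edges with $w(uv)\le C\min(\chi(u),\chi(v))$. The *scales* of a sheet are its minimum $\chi$-value times the integer powers of two.

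A *block* $X$ of scale $s=s(X)$ is a component of the graph formed by the sheet's states with $s/K\le\chi\le Ks$ and the edges of weight at most $Ks$ between them. Its *core* consists of its states with $s/3\le\chi\le2s$.

Each state lies in at most 15 blocks. Along the edges defining a sheet, $\chi$ changes by a constant factor. A traversal therefore finds all blocks of a layer with $O(M+N)$ operations.

### 3.3 Transitions and domains

The patches of each layer are grouped into *domains*. The only domain of layer $J+1$ is $V$. Suppose the domains of all layers above $j$ are defined.

Each edge $uv$ gives a *transition* of weight $w(uv)$ from the state $(u,j)$. Let $j'\ge j$ be least such that $v$ lies in the layer-$(j'+1)$ domain of $u$. If $v\in L_{j'}$, the transition leads to the state $(v,j')$. Otherwise it is *terminal* and ends at the vertex $v$.

A transition from a state of a block $X$ is *short* for $X$ if it weighs at most $Ks(X)$. We say that $X$ *rests on*:

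- a vertex $b$, if a short terminal transition from $X$ ends at $b$;
- a block $X'$, if $s(X')\le s(X)/2$ and a short transition leads from $X$ to a state of $X'$.

This relation is acyclic. Define
$$\Delta(X)=7K^3|X|s(X)+\max\Bigl(\{|Z|\rho(Z):\text{atom }Z\text{ meets }X\}\cup\{\Delta(X'):X\text{ rests on }X'\}\Bigr).$$
For a state $y$, let $\Delta(y)$ be the maximum over the blocks containing it. Note that $\Delta(y)\ge\chi(y)$.

Join two layer-$j$ patches in the same layer-$(j+1)$ domain if some edge $uv$ between them satisfies
$$w(uv)\le C\min(\Delta(u,j),\Delta(v,j)).$$
The resulting components are the domains of layer $j$.

**Lemma 3.** A transition of weight $w$ between states $x$ and $y$ satisfies $|\chi(x)-\chi(y)|\le w$. If the states lie in different sheets, then $\min(\chi(x),\chi(y))<w/C$.*Proof.* Within a patch, this follows from the definitions. Otherwise the two patches are disjoint, so both $\chi$-values are at most $w$. Take the lowest-level part containing both endpoints. At the next level they lie in different parts of the same set $S$. So one endpoint has $\chi\le f_S<w/C$. ∎

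**Lemma 4.** Let $X$ be a block of layer $j$.

1. If a short transition of weight $w$ leads from $X$ to a state $y$ of another domain, then $\Delta(y)<w/C$.
2. There are blocks $X=X_1,\dots,X_r$ in the domain of $X$, each resting on the next, and an atom $Z$ meeting $X_r$, with $\Delta(X)=O(\sum_i|X_i|s(X_i)+|Z|\rho(Z))$. In particular, $\Delta(X)=O(c_js(X))$.
3. Every part of level $j$ and every domain of layer $j$ is connected by edges along which $\rho$ changes by a factor $O(c_j^2)$.

*Proof.* For item 1, let the transition be $(u,j)\to(v,j')$. The vertices $u,v$ lie in different layer-$j'$ domains inside one layer-$(j'+1)$ domain. So $\min(\Delta(u,j'),\Delta(v,j'))<w/C$. But $\Delta(u,j')\ge\chi(u,j)\ge w/K^2$.

For item 2, follow the maximizers in the definition of $\Delta$ until reaching an atom or leaving the domain. In the latter case item 1 bounds the remaining term by $s(X_r)$. The scales at least halve at each step, and all the blocks and atoms involved have fewer than $c_j$ vertices.

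Item 3 follows from item 2 together with (2), (4) and (5). ∎

### 3.4 Potentials

A *route* is a sequence of transitions whose last one is terminal. If it ends at $b$, its *value* is its length minus $\rho(b)/2$. Let $\phi(y)$ be the least value of a route from the state $y$. Fix an optimal route, with endpoint $b(y)$ and length $\operatorname{len}(y)$.

**Lemma 5.** We have $0<\phi(y)\le2\chi(y)$ and $\rho(b(y))\le\operatorname{len}(y)\le2\phi(y)$.

*Proof.* By (2), the last edge of a route to $b$ weighs at least $\rho(b)$. This gives everything except $\phi\le2\chi$, which we prove by induction on $\chi$.

Follow a shortest path out of the patch, and let $w$ be the weight of its last edge. The state before that edge has $\chi=w$. By Lemma 3, the edge is terminal or reaches a state with $\chi<w/C$. Hence $\phi(y)\le\chi(y)+2w/C\le2\chi(y)$. ∎

For $0\le\lambda\le\phi(y)$, let $X(y,\lambda)$ be the block containing $y$ whose scale satisfies $s\le\chi(y)+\lambda<2s$. By Lemma 5, $y$ lies in its core.

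**Lemma 6.** Let $x\to y$ be a transition of weight $w$. If $0\le\lambda\le\phi(y)$ and $\lambda+w\le\phi(x)$, then $X(x,\lambda+w)$ equals or rests on $X(y,\lambda)$. Also, if $x$ is the last state of an optimal route to $b$, then $X(x,\phi(x))$ rests on $b$.

*Proof.* Let $s,s'$ be the scales of the two blocks. We have $w<2s$, so the transition is short.

Suppose $x,y$ share a sheet. Then $\chi(x)+\lambda+w\ge\chi(y)+\lambda$, so $s=s'$ or $s\ge2s'$. In the first case the blocks coincide.

If they lie in different sheets, then $w\le2\chi(x)$ and Lemma 3 give $\chi(y)<w/C$. So $s'\le3\chi(y)\le s/2$.

For the last claim, the final edge weighs at most $2\phi(x)$, which is less than four times the scale of $X(x,\phi(x))$. ∎

To compute $\phi$, process each block after those on which it rests. Run a pass on it, with initial values taken from the transitions out of its states. A terminal transition to $b$ contributes $w-\rho(b)/2$. Any other contributes $w$ plus the best value found so far at its end. By Lemma 6 and induction along an optimal route, the value of $y$ is exact after the pass on $X(y,\phi(y))$. Tight transitions then give $b(y)$ and $\operatorname{len}(y)$.

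The *exits* of a block $X$ are:

- the vertices $b(y)$, for states $y$ in $X$ or one short transition away from it;
- the ends of short terminal transitions from $X$.

By Lemmas 3 and 5, every exit $b$ lies within $9Ks(X)$ of $X$ and has $\rho(b)\le9Ks(X)$.

A vertex is a *low neighbour* of $X$ if it is reached by a short transition that is terminal or leads to a state with $\chi<s(X)/K$.

A layer-$J$ domain is *sealed* if each of its blocks $X$ satisfies the following, with $\eta=s(X)/K$:

- every exit is within $F$-distance $\eta$ of its root;
- the roots $a,a'$ of any two exits satisfy $N\gamma(a,a')\le\eta$.

Any two exits of such a block are within distance $3\eta$. To test the condition, sort $T_0\setminus F$, multiply its weights by $N$, and build its Kruskal merge tree. This costs $O^*(|A|\log N)=O^*(N)$. Since $\gamma$ is an ultrametric, one lowest-common-ancestor query per exit then suffices.

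## 4. A grid of scales

Call a vertex *charted* if it lies in a large part of level $J$ or in an unsealed domain of layer $J$. Only these vertices will need integer scales.

Put $W=h+\lceil\log N\rceil$. Write $x\approx y$ if $|\log(x/y)|=O(W)$. A vertex $u$ is *near* a pair $(v,z)$ if $\rho(u)\approx z$ and $\operatorname{dist}(u,v)\le2^{O(W)}z$. It is near the vertex $v$ if it is near $(v,\rho(v))$. We compose these relations only a bounded number of times, so all implied constants are absolute.

A *group* is a large part of level $J$ or a domain of layer $J$. For $v$ in a part $P$ of the first kind, put $\operatorname{top}(v)=f_P(v)$. For $v$ in a domain, with layer-$J$ patch $P$, put $\operatorname{top}(v)=\max(f_P(v),\Delta(v,J))$.

In both cases $\operatorname{top}(v)\le N^{O(1)}\rho(v)$. By (4), each group is connected by its *group edges*, those with $w(uv)\le2C\min(\operatorname{top}(u),\operatorname{top}(v))$.

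**Lemma 7.** Let $Q$ be a subset of a group, connected by group edges, on which $\rho$ varies by a factor at least $2^r$. Then the group contains $\Omega(r)$ vertices, each near some vertex of $Q$. In particular, $\rho$ varies by a factor $2^{O(k)}$ on a group of $k$ vertices.

*Proof.* Give each vertex $u$ of the group a mass $\rho(u)$. In a domain, give it a second mass $\chi(u,J)$.

By (2), the intervals $[\rho(v),2C\operatorname{top}(v)]$, for $v\in Q$, cover the range of $\rho$ on $Q$. Let $z$ lie in the interval of $v$. We claim that there are masses, each $O(z)$, with total $\Omega(z)$, located within distance $N^{O(1)}z$ of $v$.

If $z\le2Cf_P(v)$, take the masses $\rho$ along the $F$-path from $v$ inside $P$.

Otherwise $\chi(v,J)<z\le2C\Delta(v,J)$. Apply Lemma 4(2) to the block attaining $\Delta(v,J)$. Take the masses $\chi$ in the blocks $X_i$ and the masses $\rho$ in $Z$. Each state lies in at most 15 blocks, so the claim holds.

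Discard the masses below a sufficiently small constant times $z/N$. The total is still $\Omega(z)$, and by (5) the remaining masses belong to vertices near $v$.

Now let $z$ run through $r$ successive doublings across the range. For each $z$, the chosen masses $\mu$ satisfy $\sum\mu/z=\Omega(1)$. A fixed mass contributes $O(1)$ over all $z$, by a geometric sum. So $\Omega(r)$ distinct masses occur. ∎

**Lemma 8.** Fix a constant $\kappa$. In $O^*(M+N)$ time we can construct the following.

1. A *grid* $\sigma_0<\sigma_1<\cdots$ of size $O^*(N)$, with $\sigma_{i+1}\ge2\sigma_i$.
2. For each charted $v$, a *base* $g(v)\le\epsilon\rho(v)/C$ with $g(v)\approx\rho(v)$.
3. A set of $O(N/c_J)$ *hubs*. Each has a base $g$, an anchor called its *site*, and an interval of $O(W)$ grid indices. On this interval the grid doubles exactly, from a value at most $g$ to a value at least $2^{\kappa W}g$.
4. For each charted $v$, a hub of base $g(v)$ whose site is within $g(v)$ of the root of $v$.
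5. For each block $X$ of charted vertices and each exit $b$, a hub of base $g(v_X)$ whose site is within $g(v_X)$ of the root of $b$. Here $v_X$ is a fixed vertex of $X$.

*Proof.* We first put the charted vertices into $O(N/c_J)$ *batches*, with $\rho(u)\approx\rho(v)$ inside each batch. We also exhibit $O(N/c_J)$ *landmarks*, pairs consisting of an anchor and a number, such that every charted vertex is near one. Landmarks are used only for counting. A vertex in two groups may use either batch.

*Groups with $k\ge c_J$ vertices.* Double the least $\rho$-value repeatedly, and cut the range into intervals of ratio $2^W$. By Lemma 7 this takes $O(k+W)$ additions and gives $O(1+k/W)$ batches. In a traversal of the group edges, each vertex finds its batch from its neighbour's with $O(1)$ comparisons.

From any vertex $v$ of the group, grow a connected set until it has $c_J$ vertices or its $\rho$-values vary by more than $2^W$. Directly or by Lemma 7, we obtain $\Omega(c_J)$ vertices near $v$. Choose a maximal collection of vertices $v$ for which these sets are disjoint. The pairs $(\operatorname{root}(v),\rho(v))$ are the required landmarks.

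*Large parts with fewer than $c_J$ vertices.* Some vertex has $f_P>\delta/C$, and $\rho\le\delta/\epsilon$ always holds. So $\rho\approx\delta$ throughout the part. All these parts share one batch and one landmark $(a,\delta)$, where $a$ is any anchor.

*Unsealed domains with fewer than $c_J$ vertices.* Take a block violating the sealing condition. Suppose one of its exits $b$ is too far from its root. Then $\rho(b)\approx s(X)$, and the whole domain is near $b$. Moreover $b\notin L_J\cup A$, so $b$ lies in a large part of level $J$. Use the batch and landmark of $b$.

Otherwise some edge $e\in T_0\setminus F$ attains $\gamma(a,a')>\eta/N$ for two exit roots. By (3), $w(e)\approx s(X)$. Use one batch and one landmark for each such edge $e$.

*The grid.* For each batch compute $\epsilon\min\rho/C$, and sort these numbers. Scan them upwards. The first is a base, and a later number becomes a new base if it exceeds $2^W$ times the current base. Each batch receives the current base.

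For each base $g$ in order, append $g$ to the grid if the grid is empty or $g$ is at least twice its last value. Then extend the grid by doubling until it reaches $2^{\kappa W}g$. This costs $O(W)$ operations per batch.

*The hubs.* The *clusters* of a base $g$ are the classes of anchors under the relation $N\gamma(a,a')\le g$. By (3), each has diameter at most $g$. Create one hub for each pair (base, cluster) required by items 4 and 5, with any anchor of the cluster as its site. These pairs are found by sweeping the bases upwards and relabelling the smaller cluster at each merge.

For a required pair $(g,Q)$, there is a landmark $(a,z)$ with $g\approx z$ and $\operatorname{dist}(a,Q)\le2^{O(W)}g$. Successive bases differ by more than a factor $2^W$. So each landmark accounts for $O(1)$ pairs with $a\in Q$.

If $a\notin Q$, then by (3) the cluster $Q$ merges within the next $O(1)$ bases. There are fewer than $2|A|$ distinct clusters in total. Hence there are $O(N/c_J)$ hubs. ∎

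Let $\operatorname{ind}(x)$ be the number of grid values below $x$. Always $|\operatorname{ind}(x)-\operatorname{ind}(y)|\le1+|\log(x/y)|$.

## 5. Alarms

The solver has a clock $t$, initially $-\infty$. Some vertices are *awake*. Anchors always are. Any other vertex is charted and has a known $\operatorname{ind}(\rho(v))$ when it becomes awake.

### 5.1 Stations

A *station* has a site, an interval of grid indices, and a nonincreasing key $U\ge d(\text{site})$, initially infinite. Hubs are stations. A non-anchor vertex $v$ gets a station with site $v$ when it becomes awake, or when it is needed as a parent below.

For $v\in A_{j-1}\setminus A_j$, let $p(v)$ be its nearest ancestor in $A_j$. Put
$$\ell(v)=\rho(v)+\operatorname{dist}_F(v,p(v))\le(c_j+1)\rho(v).$$
To create the station of $v$, set $i=\operatorname{ind}(\ell(v))$ and $x=p(v)$. While $x\notin A$ and $\ell(x)\le\sigma_i$, replace $(x,i)$ by $(p(x),i+1)$. Then:

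- If $x\notin A$, the parent is the station of $x$, created if necessary.
- If $x\in A$, increase $i$ once more. The parent is the hub of the awake vertex that caused the creation.

The final $i$ is the station's *top index*. The two sites are within distance $\sigma_i$, and the parent's top index is at least $i+1$. Extend the parent's interval down to $i+1$ if necessary.

A chain of parents has length at most $J+1$. On the chain above an awake $v$, the vertex stations have top scales between $\rho(v)$ and $2^{O(W)}\rho(v)$. We fix $\kappa$ large enough that all these indices lie in the interval of the hub of $v$, where the grid doubles exactly.

An *alarm* is a pair (station, index). The parent of an alarm with index $i$ is the alarm with index $i+1$. It lies in the same station or, if $i$ is the top index, in the parent station.

An awake non-anchor $v$ extends its interval to include two special alarms:

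- its *wake alarm*, with $\rho(v)\le\sigma_i<2\rho(v)$;
- its *run alarm*, with $\epsilon\rho(v)/64<\sigma_i\le\epsilon\rho(v)/32$.

The station of $v\in A_{j-1}\setminus A_j$ uses $O(h+\log c_j)$ indices. It finds them in as many steps, starting from $\operatorname{ind}(\rho(v))$ or from the top index of a child. By (1) and Lemma 8, the number of alarms and the cost of creating them are $O^*(NB)$.

*Lowering* a key to $x$ means replacing $U$ by $\min(U,x)$. We then lower the parent's key to $U+\sigma_i$, where $i$ is the top index, and continue up the chain.

Anchors have keys too. One Fibonacci heap holds each anchor with time $U$, and each hub with time $U-2\sigma_{\rm top}$.

### 5.2 Ringing

The top alarm of a hub is *activated* when its heap time is at most $t$. Any other alarm is activated as soon as it exists and its parent has rung. If its parent is in another station, we first lower its own key to the parent's key plus $\sigma_i$.

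An activated alarm *rings*, once, when a check finds $U\le t+2\sigma_i$. It is checked on activation, whenever its key is lowered, and at each *tick* of index $i$. Each station has at most one activated alarm that has not rung.

An activated alarm subscribes to the ticks of index $i$. It unsubscribes at the first tick with $t>U+\sigma_i$. If this inequality already holds on activation, it rings without subscribing.

Indices with subscribers are kept in a sorted list. Each has a next tick time $z_i$. On insertion or renewal at time $t$, let $k$ be the next larger listed index, and set
$$z_i=\begin{cases}z_k&\text{if $k$ exists and }z_k\le t+\sigma_i,\\ t+\sigma_i/2&\text{otherwise.}\end{cases}$$
On reaching a tick time, we first renew or delete the due indices in decreasing order, and then perform the checks.

**Lemma 9.** An alarm that has rung satisfies $U\le t+2\sigma_i$. An alarm that has not rung satisfies $U>t+\sigma_i$. The total cost is $O^*(NB)$, plus $O^*(1)$ per lowering.

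*Proof.* The first statement is immediate. For the second, an activated alarm was last checked at most $\sigma_i$ ago. An inactive top alarm of a hub has $U>t+2\sigma_i$. Any other inactive alarm has a parent that has not rung. By induction, $U+\sigma_i\ge U_{\rm parent}>t+2\sigma_i$.

The rule keeps $z_i$ nondecreasing in $i$. So the next tick is at the front of the list.

We claim that consecutive ticks of a listed index $i$ are at least $\sigma_i/2$ apart. Each tick time of $i$ was created as $t_0+\sigma_k/2$ by some $k\ge i$, which holds it until it occurs. Consider two such times that are pending together, created by $k<k'$.

- If $k$ created its time later, its rule shows that the other time exceeds $t_0+\sigma_k$.
- If $k'$ created its time later, at $t_0$, that time is at least $t_0+\sigma_k$. The time held by $k$ is at most $t_0+\sigma_k/2$.

In both cases they differ by at least $\sigma_k/2$. If two ticks were never pending together, the second was created no earlier than the first occurred. This proves the claim.

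On activation $U\le t+5\sigma_i$. Each alarm therefore sees $O(1)$ ticks.

It remains to find insertion positions. The top alarm of a hub searches the list in $O(W)$ time. For another alarm, if its parent is subscribed, the position is just before $i+1$. If its parent is not subscribed, then $t>U_{\rm parent}+2\sigma_i\ge U+\sigma_i$, so no insertion is needed. Finally, there are only $O(N/c_J)$ heap extractions. ∎

### 5.3 Learning a scale from a countdown

**Lemma 10 (probe).** Let $X$ be a block of charted vertices, let $b$ be an awake exit, and put $\eta=s(X)/K$. Suppose we know $y\ge\rho(b)$ with $d(b)\le t+y$. With one lowering and $O^*(1)$ further work, we can either find an index $i$ with $\eta\le\sigma_i\le y+3\eta$, or conclude that $d(b)\le t+7\eta$.

*Proof.* Take the first vertex station on the chain of $b$ whose top scale is at least $\eta$. If there is none, take the hub for $(X,b)$ from Lemma 8. Its base is at most $\eta$ and, for large enough $\kappa$, its top scale is at least $\eta$.

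Top scales at least double along the chain, so the chosen site is within $3\eta$ of $b$. Lower its key to $t+y+3\eta$.

Let $i$ be the station's largest index that has not rung, or its lowest index if all have rung. In the first case $\sigma_i<y+3\eta$, by Lemma 9. In the second case $\sigma_i\le\max(\rho(b),2\eta)$, by construction.

If $\sigma_i\ge\eta$, return $i$. Otherwise index $i+1$ belongs to the station and has rung. Then $U\le t+4\eta$, so $d(b)\le t+7\eta$. ∎

## 6. The algorithm

### 6.1 Opening domains

Domains are *open* or *closed*. Initially only the layer-$(J+1)$ domain $V$ is open. A domain is *exposed* if the domain containing it in the next layer is open. It is *current* if it is exposed and closed. States and blocks inherit these terms.

We open only current, unsealed domains. A vertex will be awake exactly when all domains containing it are open. Otherwise it has exactly one current state. By the definition of transitions:

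> A transition from an exposed state leads to an exposed state or ends at an awake vertex.

In particular, all exits of a current block are awake.

Put $e_j=h+\lceil\log c_j\rceil$. A *$j$-estimate* for $v$ is an integer within $O(e_j)$ of $\operatorname{ind}(\rho(v))$. By Lemma 4(3), one $j$-estimate can be spread through a part of level $j$ or a domain of layer $j$ in linear time. At each vertex, $O(1)$ comparisons with grid values spaced $e_j$ apart restore the error to at most $e_j$.

Given a $j$-estimate for one of its vertices, we *locate* a part of level $j$ as follows.

1. Spread the estimate through the part.
2. For each atom meeting $A_{j-1}$, find its exact index in $O(e_j)$ steps and make its vertices awake.
3. Recursively locate each large part of level $j-1$ inside it.

For step 3, if the subpart has at least $c_{j-1}$ vertices, find one exact index in $O(e_j)$ steps. Otherwise it has a vertex with $\delta/(Cc_{j-1})<\rho\le\delta/\epsilon$. Then $\operatorname{ind}(\delta)$, computed once, is a $(j-1)$-estimate.

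Initially we locate all large parts of level $J$, using binary search in the grid or $\operatorname{ind}(\delta)$. This leaves exactly $V\setminus L_J$ awake.

To *open* a layer-$j$ domain $Y$, given one $j$-estimate, spread the estimate and locate its patches of level exactly $j$. This wakes exactly $Y\setminus L_{j-1}$. By (1), all locating and opening costs $O^*(M+NB)$.

### 6.2 Basic operations

Each vertex has a tentative distance $D(v)$, initially infinite. Each non-anchor atom $Z$ has a recursive solver for $H[Z]$, with parameters $\epsilon/16$ and $\delta_Z=\epsilon\rho(Z)/16$.

- **Hook$(v)$.** If $v$ is awake, lower its key to $D(v)$. Otherwise let $y$ be its current state, and lower the key of $b(y)$ to $D(v)+\operatorname{len}(y)$. We hook $v$ whenever $D(v)$ decreases and whenever a domain containing it opens.
- **Give$(v,x)$.** Set $D(v)\leftarrow\min(D(v),x)$.
- **Scan$(u)$.** Call Give$(v,D(u)+w(uv))$ for every edge $uv$.
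- **Solve$(X)$.** Run a pass on $X$ from the values $D$. Give each vertex its result, then scan every vertex of $X$.
- **Start$(X)$.** If $X$ is unstarted, mark it started, call Start on every block resting on $X$, and then call Solve$(X)$.

An Offer calls Give. Offers, and values sent by Scan between different atoms, are also forwarded to the solver of the receiving atom. A value is not forwarded if it would be illegal for that solver.

### 6.3 Events

Alarms ring immediately. The following events are queued and executed one at a time, each at most once. To *certify* a vertex is to report it with value $D(v)$, unless it was already reported.

**Anchor.** When an anchor $a$ has key $U\le t$, call Give$(a,U)$. Scan and certify $a$, and start the blocks resting on $a$.

**Wake.** When the wake alarm of $b$ rings, start the blocks resting on $b$.

**Run.** When the run alarm of a vertex in atom $Z$ rings:

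1. If this is the first Run event of $Z$, start every block meeting $Z$.
2. Call $\mathrm{Advance}(t+2\delta_Z)$ on the solver of $Z$.
3. Give each reported vertex its value, scan it and certify it.

**Decide.** This event applies to a block $X$ that is started and current. It is skipped if the domain has opened in the meantime. Let $s=s(X)$, and let $j$ be the layer of $X$.

1. Unless the domain is sealed, probe each exit with $y=\Delta(X)+9Ks$. If a probe returns an index, it is a $j$-estimate for the vertices of $X$, by Lemma 4(2) and (5). In that case open the domain and stop.
2. For each vertex in $X$, or joined to $X$ by an edge of weight at most $Ks$, start every block containing it that belongs to an open domain and has scale at least $s/K^2$.
3. Call Solve$(X)$. The block is now *waiting*.

**Finish.** When all low neighbours of a waiting block $X$ are certified, call Solve$(X)$ and certify its core. The block is now *finished*. This event takes place even if the domain has opened since Decide.

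The solver is *quiet* when no event, tick or heap entry is due. During $\mathrm{Advance}(\tau)$, it works until quiet and then moves the clock to the next tick, the next heap time or $\tau$, whichever comes first. It returns when quiet at time $\tau$.

## 7. Correctness

Fix a legal sequence of operations and its function $d$. Fix also a shortest-path forest for $d$, rooted at offers. In the analysis, the clock passes through all intermediate real times. By legality,
$$\text{every offer of value at most }t+\delta\text{ is made before the clock reaches }t.\tag{6}$$

**Lemma 11.** Tentative distances and keys are upper bounds on the corresponding values of $d$. Moreover:

1. If $X$ starts at time $T$, then $d(v)\le T+\Delta(X)$ for all $v\in X$.
2. If Decide$(X)$ reaches step 2 at time $T$, then every exit $b$ satisfies $d(b)\le T+7s(X)/K$.

*Proof.* We use induction over the execution. Every update adds an upper bound on a distance to an existing upper bound, except for probes. Those are justified by item 1.

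For item 1, let $s=s(X)$. The block has diameter at most $(|X|-1)Ks$. There are four ways it can start.

- It rests on $b$, whose Anchor or Wake event occurs. Then $d(b)\le T+4\rho(b)\le T+4Ks$, and $b$ is one short edge away.
- It rests on a started block $X'$. Then some vertex of $X$ has $d\le T+\Delta(X')+Ks$.
- It meets an atom $Z$ with a Run event. Then every vertex of $Z$ has $d\le T+|Z|\rho(Z)$.
- It is started in step 2 of Decide$(X')$. By item 2 and Lemma 5, some vertex of $X$ has $d\le T+6Ks(X')\le T+6K^3s$.

The definition of $\Delta(X)$ covers all four cases.

For unsealed domains, item 2 is Lemma 10. A block of a sealed domain can start only in the first two ways. We show by induction that its exits have $d\le T+7\eta$ already at its start time $T$, where $\eta=s/K$. Since its exits are within $3\eta$ of each other, it suffices to find one with $d\le T+4\eta$.

In the first case, $b$ is such an exit, since $\rho(b)\le\eta$.

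In the second case, let $y$ be the state of $X'$ reached by the short transition. Then $b(y)$ is an exit of both blocks. If $X'$ is in the same domain, induction gives $d(b(y))\le T+7\eta/2$. Otherwise Lemmas 4(1) and 5 give
$$d(b(y))\le T+5\Delta(y)\le T+5Ks/C\le T+\eta.\qquad∎$$

Call $v$ *done* if it has been scanned with $D(v)=d(v)$.

**Lemma 12.** The following hold throughout the execution.

- **(A)** Certified vertices are done. A Run event leaves the vertex whose alarm caused it certified.
- **(B)** When $X$ begins waiting at time $T$, every core vertex with $d(v)\le T+s(X)/8$ is done.
- **(C)** That block finishes by time $T+s(X)/8$.

*Proof.* We use induction over the execution. We first derive four claims from the validity of (A)–(C) so far.

**Claim 1.** Suppose the solver is quiet at time $t$ and $D(v)=d(v)$. If $v$ is awake and $d(v)\le t$, then $v$ is certified. If $v$ has current state $y$ and $d(v)+\phi(y)\le t$, then $X(y,\phi(y))$ is waiting or finished.

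In the first case the key of $v$ is at most $t$. So its Anchor or Run event has occurred.

In the second case, Hook has made the key of $b=b(y)$ at most $t+\rho(b)/2$. By Lemma 9, the Anchor or Wake event of $b$ has occurred. Applying Lemma 6 backwards along the optimal route shows that $X(y,\phi(y))$ has started. It is current and the solver is quiet, so it is waiting or finished.

**Claim 2.** Consider any moment outside a call of Start. Suppose $v$ is not done and $\lambda=t-d(v)>0$. Then $v$ has an exposed state $y$ in an unstarted block $X$, called its *owner*, with
$$\lambda\le\phi(y),\qquad \chi(y)+\lambda\le2s(X).\tag{7}$$

First suppose the solver is quiet. Along the shortest-path forest, we construct a state $y$ with $\lambda<\phi(y)$ and take $X(y,\lambda)$ as the owner.

Suppose $v$ is a root or its predecessor is done. Then $D(v)=d(v)$, using (6). By Claim 1 and (A), $v$ is not awake. Let $y$ be its current state. No block with $y$ in its core is waiting or finished, because (A)–(C) would then make $v$ done. So all those blocks are unstarted, and Claim 1 gives $\lambda<\phi(y)$.

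Otherwise the predecessor has an exposed state $x$ with $\lambda+w<\phi(x)$, where $w$ is the weight of the forest edge. The transition from $x$ along this edge is not terminal, since that would give $\phi(x)\le w$. It leads to an exposed state $y$ with $\phi(y)\ge\phi(x)-w>\lambda$. By Lemma 6, the predecessor's owner equals or rests on $X(y,\lambda)$. So $X(y,\lambda)$ is unstarted.

Now consider the work performed while the clock stays at $t$. Use the owners at a quiet time $t'<t$. For $t'$ close enough to $t$ they do not depend on $t'$, and (7) holds in the limit.

It remains to show that once an owner completes Start, the vertices it owns are done. Take such a vertex and follow its forest path backwards as long as the owner stays the same. We reach a root, or a vertex whose predecessor was done at $t'$, or one whose predecessor's owner rests on this block. In the last case that owner completes Start before this block's Solve, so the predecessor is done by induction. Hence Solve finds the exact distance and scans the vertex. This proves Claim 2.

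**Claim 3.** In Claim 2, let $vx$ be an edge of weight $w\le2\lambda$, and suppose the transition along it from $y$ leads to a state $y'$. Then every block containing $y'$ of scale at most $s(X)/2$ is unstarted. This includes the block of least scale containing $y'$.

By (7), $w\le4s(X)$. So the unstarted owner $X$ rests on all these blocks. Also $\chi(y')\le\chi(y)+w\le6s(X)$. The least scale is below $2\chi(y')/K\le s(X)/2$.

**Claim 4.** After step 2 of Decide$(X)$, at any moment outside Start, a low neighbour $u$ of $X$ is done if $t-d(u)\ge2s(X)/K$.

Suppose not, and let $j'$ be the layer in the definition of the transition from $X$ to $u$. If the owner of $u$ has layer at most $j'$, its state has $\phi\le2\chi<2s(X)/K$, contrary to (7).

If the owner has a higher layer, its domain contains $X$ and was open during Decide. By (7), its scale is at least $s(X)/K$. So step 2 started it, again a contradiction.

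We now verify (A)–(C).

**Anchor events.** An anchor $a$ has no states. If $d(a)<t$, Claim 2 shows that it is already done. Otherwise $t\le d(a)\le U\le t$, so its value is exact.

**Run events.** A *tight entry* of an atom $Z$ is an offer to some $x\in Z$ of value $d(x)$, or a value $d(u)+w(ux)=d(x)$ with $u\notin Z$. We show that after step 1, every tight entry of value at most $t+3\delta_Z$ has been sent.

For offers, this follows from (6), since $3\delta_Z\le\delta$.

For an edge $ux$ of weight $w$, equation (2) gives
$$\lambda=t-d(u)\ge w-3\rho(Z)/16>w-\rho(Z)/2\ge w/2.$$
Suppose $u$ is not done, and consider the transition from its owner state to $x$. If it is terminal, then $\phi\le w-\rho(Z)/2<\lambda$, contrary to (7). Otherwise Claim 3 gives an unstarted block meeting $Z$, contrary to step 1.

The same holds at every earlier Run event of $Z$. So no tight entry was illegal when first sent. Furthermore, the sequence given to the solver of $Z$ can legally be extended by all remaining tight entries. For that extension its distance function is exactly $d$ on $Z$. By (S1), its reports are exact.

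The vertex whose alarm rang has $d\le t+\delta_Z$, by Lemma 9. By (S2), it has been reported.

**Decide and Finish.** Let $X$ have layer $j$ and scale $s$, and let it begin waiting at time $T$. Let $v$ be a core vertex. By Lemmas 5 and 11,
$$d(v)\le T+7s/K+4\chi(v,j)\le T+9s.$$
Take the maximal suffix of its forest path that lies in $X$ and uses edges of weight at most $Ks$. Let $x$ be its first vertex.

If $x$ is a root, its offer has been made. This follows from (6), because (5) gives $9s\le\delta$.

Otherwise let $u$ be the predecessor of $x$, and let $w=w(ux)$. Consider the transition from $(x,j)$ to $u$. If it were short and reached a state with $s/K\le\chi\le Ks$, Lemma 3 would put that state in the same sheet and hence in $X$. This contradicts maximality. Two cases remain.

*Case 1: $w>Ks$, or the transition reaches a state with $\chi>Ks$.* By Lemma 3, $d(v)-d(u)\ge\max(w,126s)$. Therefore $T-d(u)\ge\max(w/2,63s)$.

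Suppose $u$ is not done after step 2. The transition from its owner state to $x$ reaches an exposed state $(x,j')$ with $j'\ge j$. If $j'=j$, Claim 3 says that $X$ is unstarted, which is false.

If $j'>j$, the block of least scale containing $(x,j')$ lies in an open domain. Its scale is at least $\chi(x,j')/K\ge s/K^2$. So step 2 started it, contrary to Claim 3. Hence $u$ is done before step 3.

*Case 2: $u$ is a low neighbour.* Then $d(v)-d(u)\ge s/3-s/K\ge s/4$. If $d(v)\le T+s/8$, Claim 4 shows that $u$ is done before step 3. In any case, $u$ is certified and therefore done before Finish.

In both cases $x$ has its exact value before the relevant Solve. This proves (B), and proves (A) for Finish.

**The deadline.** Suppose $X$ is the first block to remain waiting when the solver is quiet at its deadline $T+s/8$. By Lemmas 5 and 11, each low neighbour $u$ has $d(u)\le T+11s/K$. By Claim 4, $u$ is done at time $t_1=T+13s/K$.

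Apply Claim 1 when the solver is quiet at $t_1$. If $u$ is awake, it is certified. Otherwise its current state has $\chi<s/K$ and $\phi<2s/K$. So it lies in the core of a waiting or finished block of scale at most $3s/K$. That block finishes by time
$$t_1+\frac{3s}{8K}<T+\frac{14s}{K}<T+\frac s8.$$
Thus all low neighbours of $X$ are certified before its deadline, and $X$ finishes. This contradiction proves (C). ∎

Condition (S1) follows from (A).

For (S2), every state has $\phi\le2\delta/C$, by (5) and Lemma 5. By Claim 2, a vertex $v$ is done by time $d(v)+3\delta/C$. By Claim 1 it is then certified, or lies in the core of a waiting block of scale at most $3\delta/C$. By (C), it is certified before time $d(v)+\delta$.

## 8. Running time

The minimum spanning trees take $O^*(M+NB)$ time by [2], after padding with parallel edges if necessary.

Each vertex has at most $J$ states, and each state lies in at most 15 blocks. So the transitions, the resting relation, the exits and the low-neighbour lists have total size $O^*(M+N)$. The products $|X|s(X)$ and $|Z|\rho(Z)$ take $|X|$ and $|Z|$ additions.

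Each block is started, decided and finished at most once. Each domain opens at most once. A counter for each block detects when all its low neighbours are certified. Every vertex is scanned $O(J)$ times, and the solver of an atom $Z$ is advanced at most $|Z|$ times.

Together with Lemmas 8 and 9 and Section 6.1, this bounds the nonrecursive work by $O^*(M+NB+q)$. Recursive solvers receive $O^*(M+N)$ operations, plus at most one for each external offer. An external operation therefore costs $O^*(1)$ over all levels.

It remains to count the recursive graphs.

- The atoms are disjoint and have rank less than $J$.
- Each patch has one pass, for $\chi$.
- Each block has at most four passes: for $\phi$, Start, Decide and Finish.

So in layer $j$ every vertex and edge takes part in at most $1+4\cdot15=61$ passes, all on graphs of rank less than $j$. Let $a_J$ be the cost per unit of $M+NB$ at rank at most $J$. Then
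$$a_J\le h^{O(1)}+62\sum_{j<J}a_j,$$
which gives $a_J\le63^Jh^{O(1)}$. This proves Proposition 2 and Theorem 1. ∎

## References

1. E. W. Dijkstra. A note on two problems in connexion with graphs. *Numerische Mathematik* 1, 1959.
2. M. L. Fredman and R. E. Tarjan. Fibonacci heaps and their uses in improved network optimization algorithms. *J. ACM* 34, 1987.
3. M. Thorup. Undirected single-source shortest paths with positive integer weights in linear time. *J. ACM* 46, 1999.
4. S. Pettie and V. Ramachandran. A shortest path algorithm for real-weighted undirected graphs. *SIAM J. Comput.* 34, 2005.
5. R. Duan, J. Mao, X. Shu and L. Yin. A randomized algorithm for single-source shortest path on undirected real-weighted graphs. FOCS 2023. arXiv:2307.04139.
6. S. Yan. Lossless derandomization for undirected single-source shortest paths and approximate distance oracles.
7. R. Duan, J. Mao, X. Mao, X. Shu and L. Yin. Breaking the sorting barrier for directed single-source shortest paths. STOC 2025. arXiv:2504.17033.
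8. R. Duan, X. Mao, X. Shu and L. Yin. A faster directed single-source shortest path algorithm. ICALP 2026. arXiv:2602.07868.
9. A. Kadria and L. Roditty. A faster undirected single-source shortest path algorithm. arXiv:2609.15247, 2026.
10. V. Grishin and A. L. Zabokritskiy. Improved bounds for directed SSSP in sparse and intermediate-density graphs. arXiv:2611.26453, 2026.
11. I. Gholami and M. Hajiaghayi (with D. Mittal in one version). Linear single-source shortest path and minimum cut, almost. arXiv:2611.34911, 2026.
12. P. E. Hart, N. J. Nilsson and B. Raphael. A formal basis for the heuristic determination of minimum cost paths. *IEEE Trans. Systems Science and Cybernetics* 4, 1968.
13. G. Varghese and T. Lauck. Hashed and hierarchical timing wheels. SOSP 1987.
14. D. Harel and R. E. Tarjan. Fast algorithms for finding nearest common ancestors. *SIAM J. Comput.* 13, 1984.
15. C. Levcopoulos and M. H. Overmars. A balanced search tree with $O(1)$ worst-case update time. *Acta Informatica* 26, 1988.
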